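# Projected principal component analysis in latent tree models

Claude

*Autonomous unpublished manuscript*

**Abstract.** A latent tree model is a hierarchical factor model in which neither the factors nor the hierarchy are observed. Up to logarithms, $p/\varepsilon^2$ observations determine the law of its $p$ observed variables to accuracy $\varepsilon$ in total variation. Whether a polynomial-time estimator can match this has been an open problem. For Gaussian models, we show that the sample size needed in polynomial time is $p^{3/2+o(1)}/\varepsilon^2$, where the lower bound assumes the planted clique hypothesis. The estimator repeatedly divides the variables into two groups, projects the data of one group onto the space spanned by the other, and takes principal components of the projected data. Its Kullback–Leibler loss is $O(p^{3/2}\sqrt{\log p}/n)$, with no condition on the tree, the edge strengths or the condition number. The lower bound also holds for latent tree Ising models. Hence, in both families, hiding the interior nodes creates a statistical-computational gap.

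## 1. Introduction

In many multivariate data sets, dependence arises from factors that act on nested groups of variables. Let $\mathcal T$ be a finite rooted tree with a standard normal variable at its root. For each edge $e$ from a parent $u$ to a child $v$, and for $p$ distinguished nodes $v_1,\dots,v_p$, let

$$
Z_v=\theta_eZ_u+\sqrt{1-\theta_e^2}\,\xi_v,\qquad y_i=\sigma_iZ_{v_i},\quad i=1,\dots,p, \tag{1.1}
$$

where the $\xi_v$ are independent standard normal innovations. We observe $n$ independent copies of $y=(y_1,\dots,y_p)'$, whose covariance matrix $\Sigma$ is nonsingular. The tree, the correlations $\theta_e\in[-1,1]$ and the scales $\sigma_i$ are unknown.

When $\mathcal T$ is a star, (1.1) is the one-factor model. General trees are used in phylogenetics [Felsenstein (1973)] and in machine learning [Choi et al. (2011)]. The binary counterpart is the *latent tree Ising model*: the root is a uniform sign, and the sign flips along each edge $e$ independently with probability $(1-\theta_e)/2$.

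One literature aims to recover the tree. See, for example, Erdős et al. (1999), Anandkumar et al. (2011) and Aizenbud et al. (2023). The guarantees necessarily deteriorate as edge correlations approach $0$ or $\pm1$.

A second literature aims to estimate the distribution, which requires no such restriction. If all nodes are observed, the Chow–Liu algorithm attains total variation error $\varepsilon$ from $p/\varepsilon^2$ observations, up to logarithms [Daskalakis and Pan (2021), Bhattacharyya et al. (2021), Wang et al. (2024)]. For binary models with hidden nodes, Cryan, Goldberg and Goldberg (2001) and Kandiros et al. (2023) gave polynomial-time estimators. Their sample sizes are polynomials of high degree, although a nearly linear sample size suffices with unlimited computation. This leaves open whether latent trees can be learned both efficiently and at the optimal rate.

The same question arises for (1.1). The sample covariance matrix has Kullback–Leibler loss of order $p^2/n$. If the correlations are nonnegative, the estimator studied by Soloff, Guntuboyina and Jordan (2020) has loss $O(p\sqrt{\log p/n})$. Both bounds need at least of order $p^2$ observations to be small. To our knowledge, no polynomial-time method was known to improve on this over the whole model.

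### 1.1. This paper

We build on the Projected-PCA of Fan, Liao and Wang (2016). Their idea is to project the data onto a space spanned by covariates that are related to the common component but not to the idiosyncratic errors. The projection removes most of the errors, and PCA is applied to what remains.

Model (1.1) has no external covariates, so we let one group of variables serve as covariates for another. The difficulty is to choose the groups. Cutting an edge of $\mathcal T$ would leave a single common factor, but such a cut may be computationally hard to find. We show that a weaker kind of cut can always be found, and that Projected-PCA repairs its defects at a controlled cost.

There are two main results.

1. A polynomial-time estimator has Kullback–Leibler loss $O(p^{3/2}\sqrt{\log p}/n)$ uniformly over (1.1). Thus $O(p^{3/2}\sqrt{\log p}/\varepsilon^2)$ observations suffice (Theorem 4.1).
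2. Under the planted clique hypothesis, $p^{3/2-c}/\varepsilon^2$ observations do not suffice in polynomial time for any $c>0$. This holds for both the Gaussian and the Ising model (Theorem 5.1).

The question above therefore has a negative answer in both models, and the exponent in the Gaussian model is exactly $3/2$. Our estimate is a Gaussian law that need not itself be a tree model. The lower bound allows such outputs. We do not prove a matching upper bound for the Ising model.

### 1.2. Notation and organization

Let $Y$ be the $p\times n$ data matrix and $Y_V$ its rows in $V\subset\{1,\dots,p\}$. The space $H_V=\operatorname{span}\{y_i:i\in V\}$ carries the inner product $\langle u,w\rangle=E(uw)$ and its sample version $\langle u,w\rangle_n$.

The canonical correlations $\rho_1(U,W)\ge\rho_2(U,W)\ge\cdots$ of two subspaces are the singular values of the matrix of inner products between their orthonormal bases, followed by zeros. Their sample versions are $\hat\rho_j(U,W)$. Our loss is

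$$
L(\Sigma,\hat\Sigma)=\mathrm{KL}\{N(0,\Sigma)\,\|\,N(0,\hat\Sigma)\}
=\tfrac12\{\operatorname{tr}(\hat\Sigma^{-1}\Sigma)-\log\det(\hat\Sigma^{-1}\Sigma)-p\}.
$$

By Pinsker's inequality, the total variation distance is at most $\sqrt{L/2}$. Put

$$
\eta_m=18\sqrt{m\log(ep/m)/n},\qquad \tau=\eta_5 .
$$

In Sections 2–4 we assume $p\ge5$ and $n\ge1800^2p$, so that $\eta_m\le1/100$ for all $m\le p$. The constant $C$ may change from line to line.

Section 2 defines the estimator. Section 3 analyzes it for a given hierarchy of groups, and Section 4 for the hierarchy chosen from the data. Section 5 gives the lower bound and Section 6 concludes. The proofs are in the appendices.

## 2. Hierarchical projected principal component analysis

### 2.1. Overview

A *hierarchy* is obtained by splitting $\{1,\dots,p\}$ into two nonempty sets and continuing until only singletons remain. It is *balanced* if each part has at most $5/6$ of the elements of the set it came from.

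Suppose that a split $V=A\cup B$ comes from an edge of $\mathcal T$. Then $Y_A=\lambda Z'+E$, where $Z$ contains the $n$ values of one latent variable and the error matrix $E$ is independent of $Y_B$. Let

$$
P_B=Y_B'(Y_BY_B')^{-1}Y_B .
$$

The projection $P_B$ retains about a fraction $|B|/n$ of the variation in $E$, however strongly the rows of $E$ are correlated. So $Y_AP_B$ is close to rank one. For an imperfect split, further principal components appear, and we keep those above the noise level.

### 2.2. Choosing the covariates

Fix an integer $r\ge1$. For model (1.1), take $r=1$. To split a set $V$ of size $m\ge2$, try all choices in steps 1 and 3 below until step 5 succeeds.

1. Choose a *pivot* $a\in V$ and put $V'=V\setminus\{a\}$. For linear combinations of the variables in $V'$, let $\langle\cdot,\cdot\rangle^a_n$ be the sample inner product after regression on $y_a$.

2. Call a pair in $V'$ *tight* if its correlation under $\langle\cdot,\cdot\rangle_n^a$ exceeds $3/4$ in absolute value. The *dictionary* $\mathcal D$ consists of the variables in $V'$ and, for each tight pair $i<j$, the residual of $y_j$ on $y_i$ in this inner product. Scale all its elements to unit length in the same inner product.

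3. Choose $0\le k\le r$ and $u_1,\dots,u_k,w_1,\dots,w_k\in\mathcal D$ such that $G=(\langle u_i,w_j\rangle_n^a)$ is invertible. Define a bilinear form of rank at most $r$ by
$$
\ell(u,w)=\sum_{i,j\le k}\langle u,w_j\rangle^a_n\,(G^{-1})_{ji}\,\langle u_i,w\rangle^a_n .
$$

4. Form a directed graph on $V'$. Join each tight pair in both directions. Whenever $u,w\in\mathcal D$ satisfy
$$
|\langle u,w\rangle^a_n-\ell(u,w)|>2(r+1)^2\tau, \tag{2.1}
$$
draw an arc from each index in the support of $u$ to each index in the support of $w$.

5. The choice succeeds if every strongly connected component has at most $2m/3$ elements. In that case, order the components so that arcs between them point to earlier ones. Let $A$ be the shortest initial union with $|A|\ge m/6$, and let $B=V\setminus A$.

After a success, no arc leaves $A$, and $|A|,|B|\le5m/6$. If no choice succeeds, split $V$ into two nearly equal parts. Applying this rule recursively gives a balanced hierarchy.

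### 2.3. The estimator

Given a hierarchy, we construct a centered Gaussian law $Q_V$ for each of its sets. For a singleton, use the sample second moment as the variance.

For $V=A\cup B$, standardize $\tilde Y_A=(Y_AY_A')^{-1/2}Y_A$ and apply PCA to the projected data $\tilde Y_AP_B$. The eigenvalues of $\tilde Y_AP_B\tilde Y_A'$ are $\hat\rho_j^2(H_A,H_B)$. Let $\Xi$ contain the eigenvectors whose eigenvalues exceed $(4\eta_{|V|})^2$. The estimated factors are

$$
f=\Xi'(Y_AY_A')^{-1/2}y_A .
$$

Define $Q_V$ by three successive draws:

1. Draw $y_B$ from $Q_B$.
2. Draw $f$ from its fitted Gaussian regression on $y_B$, using the maximum likelihood coefficients and residual covariance.
3. Draw $y_A$ from the conditional law of $Q_A$ given $f$.

The estimator $\hat\Sigma$ is the covariance matrix of $Q_{\{1,\dots,p\}}$.

### 2.4. Connection with reduced-rank regression and tree reconstruction

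Each step in Section 2.3 is a reduced-rank regression [Anderson (1951)], with the rank selected by thresholding as in Bunea, She and Wegkamp (2011). Recursive low-rank approximation of off-diagonal blocks is the principle of hierarchical matrices [Hackbusch (1999)].

Splitting by the components of a constraint graph goes back to Aho et al. (1981), and the form $\ell$ is a skeleton approximation [Goreinov and Tyrtyshnikov (2011)]. Unlike in tree reconstruction, our splits need not correspond to edges of $\mathcal T$. The pivot and the tight pairs are what remove all dependence on the condition number.

## 3. Projected-PCA with a given hierarchy

A simple example shows where the exponent $3/2$ comes from.

**Example 3.1.** Let the variables form $p/s$ independent groups of size $s$, with within-group correlations of order $n^{-1/2}$. No single sample correlation reliably shows whether two variables belong together. Ignoring the groups costs about $ps/n$ in the loss $L$. Estimating one unrestricted principal component per group costs about $(p/s)(p/n)$. The smaller of the two costs is largest at $s=\sqrt p$, where it is $p^{3/2}/n$.

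The estimator makes this tradeoff separately for each canonical correlation. For a split $V=A\cup B$, define

$$
R(A,B)=\sum_j\min\{\rho_j^2(H_A,H_B),\ \eta_{|V|}^2\}.
$$

**Theorem 3.1.** *Let $y\sim N(0,\Sigma)$ with $\Sigma$ any nonsingular covariance matrix. With probability at least $1-p^{-10}$, simultaneously for all hierarchies,*

$$
L(\Sigma,\hat\Sigma)\le C\Big\{\frac{p\log p}{n}+\sum_{\text{splits }(A,B)}R(A,B)\Big\},
$$

*where $C$ is an absolute constant.*

No eigenvalue gap is needed, and the hierarchy may depend on the data. Two consequences follow. The second is the statistical benchmark for the rest of the paper.

**Corollary 3.1.** (i) *Suppose that $\Sigma$ is a diagonal matrix plus a matrix of rank at most $K$, where $K\ge1$. With probability at least $1-p^{-10}$, every balanced hierarchy gives $L(\Sigma,\hat\Sigma)\le CKp\log^2p/n$.*

(ii) *With unlimited computation, $Cp\log^2p/\varepsilon^2$ observations suffice to estimate any model (1.1) within $\varepsilon\in(0,1)$ in total variation, with probability at least $9/10$.*

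## 4. Projected-PCA in latent tree models

### 4.1. Approximate cuts

Call a tree *binary* if all its interior nodes have degree three. Deleting an edge divides the leaves into two sets, which we call the sides of that edge.

**Assumption 4.1.** The vector $y$ is centered Gaussian with nonsingular covariance, and one of the following holds.

(i) It follows model (1.1), and $r=1$.

(ii) There is a binary tree with leaves $1,\dots,p$ such that the cross-covariance matrix between the two sides of each edge has rank at most $r$. The correlation matrix of $y$ has smallest eigenvalue at least $c_0>0$.

Condition (i) is our main case and places no restriction on the parameters. Condition (ii) allows an $r$-dimensional factor at each node, at the price of an eigenvalue bound. Under (ii), we run the rule of Section 2.2 with no pair declared tight. Constants are absolute under (i), and depend only on $r$ and $c_0$ under (ii).

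**Proposition 4.1.** *Under Assumption 4.1, the following holds with probability at least $1-p^{-10}$. For every $V$ of size $m\ge2$, the search in Section 2.2 succeeds, and its output satisfies*

$$
\sum_{j>8rm/s}\rho_j^2(H_A,H_B)\le C\tau^2ms\qquad\text{for every integer }1\le s\le m. \tag{4.1}
$$

Thus every computed split obeys the tradeoff in Example 3.1. Apart from $O(m/s)$ common factors, the dependence between its two parts is no larger than that of undetectable groups of size $s$.

### 4.2. Rate of convergence

**Theorem 4.1.** *Under Assumption 4.1, the estimator of Sections 2.2 and 2.3 satisfies*

$$
L(\Sigma,\hat\Sigma)\le C\,\frac{p^{3/2}\sqrt{\log p}}{n}
$$

*with probability at least $1-p^{-10}$. For fixed $r$, it uses $O(np^2+p^{4r+5})$ arithmetic operations and $O(p)$ symmetric eigendecompositions. In particular, $Cp^{3/2}\sqrt{\log p}/\varepsilon^2$ observations suffice for total variation error $\varepsilon\in(0,1)$.*

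**Remark 4.1.** A wrong split does not make later steps misspecified. Every subvector of a latent tree model is again exactly a latent tree model, so each recursive call starts from a correct model.

**Remark 4.2.** The bound improves on the loss of the sample covariance matrix by a factor $\sqrt{p/\log p}$. It is uniform over trees of any depth and degree, including those with edges that cannot be detected at the given sample size.

## 5. Computational lower bound

### 5.1. Hardness assumptions

Algorithms may use real arithmetic and sample from explicit univariate densities. A test *succeeds* if the sum of its two error probabilities is at most $1/3$ for all large $N$.

**Assumption 5.1 (Planted clique).** For every $0<\gamma<1/2$, no randomized polynomial-time test succeeds in distinguishing $G(N,1/2)$ from the same graph with a clique planted on $\lfloor N^\gamma\rfloor$ uniformly chosen vertices.

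**Assumption 5.2 (Bipartite planted clique).** Let $\alpha\ge1$, $0<\gamma<1/2$ and $n=\lceil N^\alpha\rceil$. No randomized polynomial-time test succeeds in distinguishing an $N\times n$ matrix of independent fair bits from the same matrix with a uniformly placed $\lfloor N^\gamma\rfloor\times\lfloor n^\gamma\rfloor$ submatrix of ones.

Assumption 5.1 has been standard in statistics since Berthet and Rigollet (2013). Assumption 5.2 is the rectangular version used by Brennan and Bresler (2020).

### 5.2. The exponent 3/2

A *learner* receives $n$ observations and returns a probability density, or a probability mass function in the Ising model. It runs in *polynomial time* if both producing the output and evaluating it at a point take time polynomial in $p$ and $n$. It has *sample complexity* $n(p,\varepsilon)$ if, for every model and every $n\ge n(p,\varepsilon)$, its total variation error is at most $\varepsilon$ with probability at least $9/10$.

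**Theorem 5.1.** *Fix $0<c<1/2$.*

(i) *Under Assumption 5.1, no polynomial-time learner for model (1.1) has sample complexity $O(p^{3/2-c}/\varepsilon^2)$. The same holds for latent tree Ising models.*

(ii) *Under Assumption 5.2, no polynomial-time covariance estimator based on $\lceil p^{3/2-c}\rceil$ observations has the following property: for all large $p$ and every model (1.1), $N(0,\hat\Sigma)$ is within $1/2$ of the truth in total variation with probability at least $9/10$.*

The proof of (i) uses an accuracy $\varepsilon$ that is polynomially small in $p$. Part (ii) shows that the exponent is the same at constant accuracy.

**Remark 5.1.** The hard instances are those of Example 3.1. The conversions from graphs to Gaussian samples follow Ma and Wu (2015) and Brennan and Bresler (2019). They produce one hidden group, which by itself contributes too little to the loss. We surround it with many artificial groups that a learner cannot tell apart from it.

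## 6. Conclusions

Using one group of variables as covariates for another extends Projected-PCA to hierarchical factor models with an unknown hierarchy. It learns every Gaussian latent tree model from $O(p^{3/2}\sqrt{\log p}/\varepsilon^2)$ observations in polynomial time. Under the planted clique hypothesis the exponent is optimal, while the statistical exponent is one. It remains open whether the same rate is attainable for the Ising model, or by an estimator whose output is itself a tree.

## Appendix A: Proofs for Section 3

We first compare the two inner products, then bound the loss added by one split, and finally sum over the hierarchy.

We use the interlacing of singular values. If $U\subset U_1$ and $W\subset W_1$, and the two codimensions sum to at most $k$, then

$$
\rho_j(U,W)\le\rho_j(U_1,W_1),\qquad \rho_{j+k}(U_1,W_1)\le\rho_j(U,W). \tag{A.1}
$$

**Lemma A.1.** *Let $\mathcal E$ be the event that*

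$$
|\langle u,w\rangle_n-\langle u,w\rangle|\le\eta_{|V|}\|u\|\|w\|\quad\text{for all }V\text{ and all }u,w\in H_V .
$$

*Then $P(\mathcal E)\ge1-p^{-10}$. On $\mathcal E$, all subspaces $U,W\subset H_V$ satisfy $|\hat\rho_j(U,W)-\rho_j(U,W)|\le3\eta_{|V|}$.*

*Proof.* The singular values of an $m\times n$ standard Gaussian matrix lie within $\sqrt m+t$ of $\sqrt n$, except with probability $2e^{-t^2/2}$ [Davidson and Szarek (2001)]. Put $\psi=m\log(ep/m)$ and $t=5\sqrt\psi$. After whitening, this gives the stated inequality for a fixed $V$ of size $m$.

There are at most $e^\psi$ such sets, and $\psi\ge\log(ep)$. Hence $P(\mathcal E^c)\le2p(ep)^{-11.5}\le p^{-10}$.

Write $\eta=\eta_{|V|}$. In population orthonormal bases of $U$ and $W$, the two sample Gram matrices and the sample cross-product matrix are within $\eta$ of their population versions in operator norm. Therefore $(\rho_j-\eta)/(1+\eta)\le\hat\rho_j\le(\rho_j+\eta)/(1-\eta)$. ∎

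Let $P_V^*$ be the true law of $y_V$, and put $L_V=\mathrm{KL}(P_V^*\|Q_V)$.

**Lemma A.2.** *On $\mathcal E$, every split $V=A\cup B$ satisfies $L_V\le L_A+L_B+CR(A,B)$.*

*Proof.* Fix the data and let $y$ be a new observation. Write $\eta=\eta_{|V|}$, $\rho_j=\rho_j(H_A,H_B)$ and $R=R(A,B)$. Let $F\subset H_A$ be the span of the components of $f$, and let $k=\dim F$. By Lemma A.1, every retained component has $\rho_j>\eta$. Thus $k\eta^2\le R$.

By the chain rule,

$$
\begin{aligned}
L_V={}&L_B+E\,\mathrm{KL}\{P^*(f\mid y_B)\,\|\,Q_V(f\mid y_B)\}\\
&+I(y_A;y_B\mid f)+E\,\mathrm{KL}\{P^*(y_A\mid f)\,\|\,Q_A(y_A\mid f)\},
\end{aligned}
$$

where $I$ denotes mutual information. The last term is at most $L_A$, again by the chain rule.

*The regression term.* Extend a population orthonormal basis $x$ of $H_B$ to one of $F+H_B$ by $k$ further variables $z$. Given $x$, the vectors $f$ and $z$ determine each other. The sample Gram matrix of $(x,z)$ is $I+\Delta$ with $\|\Delta\|_{\rm op}\le\eta$.

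The true conditional law of $z$ is $N(0,I_k)$. The fitted law has mean $\Delta_{21}(I+\Delta_{11})^{-1}x$ and a covariance matrix with eigenvalues in $[1-\eta,1+\eta]$. The coefficient matrix has $k$ rows and operator norm at most $2\eta$. So this term is at most $Ck\eta^2\le CR$.

*The information term.* Let $U$ be the population orthogonal complement of $F$ in $H_A$. Since $U$ is independent of $F$,

$$
I(y_A;y_B\mid f)=-\tfrac12\sum_j\log\{1-\rho_j^2(U,F+H_B)\}. \tag{A.2}
$$

Take $u\in U$ with $\|u\|=1$. Write $u=\hat u+g$, where $g$ is its sample projection onto $F$. Then $\|g\|_n^2=\langle u,g\rangle_n\le\eta\|g\|$, so $\|g\|_n\le\eta/\sqrt{1-\eta}$.

The vector $\hat u$ is a combination of discarded sample canonical variates. Its sample projection onto $H_B$ has length at most $4\eta\|\hat u\|_n$ and is sample-orthogonal to $F$, as is $\hat u$ itself. That projection is therefore also its sample projection onto $F+H_B$. For $w\in F+H_B$ with $\|w\|=1$, we obtain

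$$
|\langle u,w\rangle|\le\eta+(4\eta\|\hat u\|_n+\|g\|_n)\|w\|_n\le7\eta .
$$

So all the correlations in (A.2) are at most $7\eta$. By (A.1), they also satisfy $\rho_{j+k}(U,F+H_B)\le\rho_j$. Hence (A.2) is at most

$$
49k\eta^2+\sum_j\min(49\eta^2,\rho_j^2)\le98R.\qquad∎
$$

**Proof of Theorem 3.1.** On $\mathcal E$, each singleton has $L_{\{i\}}\le\eta_1^2$. Apply Lemma A.2 recursively. ∎

Two facts will be used below. First, in a balanced hierarchy, the sets with sizes in $(p(5/6)^{j+1},p(5/6)^j]$ are disjoint. Thus

$$
\sum_{V:\ p(5/6)^{j+1}<|V|\le p(5/6)^j}|V|\le p, \tag{A.3}
$$

and only $O(\log p)$ values of $j$ occur.

Second, every subvector $y_V$ of (1.1) has a representation on a binary tree with leaf set $V$. To obtain it, attach observed nodes as leaves and resolve nodes of high degree, using edges with $\theta_e=1$. Then delete unobserved leaves and merge the edges at nodes of degree two. Correlations are products along paths, so the cross-covariance at every edge has rank at most one. Under Assumption 4.1(ii), restricting the tree to $V$ likewise preserves the rank bound.

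**Lemma A.3.** *Consider a binary tree with $m\ge2$ leaves.*

(i) *Some edge has at most $2m/3$ leaves on each side.*

(ii) *For each integer $s\ge1$, one can delete at most $m/s$ edges so that every remaining piece contains at most $3s$ of the original leaves.*

*Proof.* Part (i) is clear for $m=2$. Otherwise, choose an interior node none of whose three branches has more than $m/2$ leaves, and cut off its largest branch.

For (ii), root the tree. While more than $3s$ leaves remain, cut off a deepest subtree containing at least $s$ remaining leaves. It contains at most $3s$ of them, and each cut removes at least $s$. ∎

**Proof of Corollary 3.1.** In (i), every split has $R(A,B)\le K\eta_{|V|}^2\le CK|V|\log p/n$. Sum using (A.3).

In (ii), Lemma A.3(i) gives a balanced hierarchy whose splits all have rank at most one. Its loss is at most $Cp\log^2p/n$ on $\mathcal E$. Compute the estimate for each of the at most $(2p)^p$ hierarchies, and select one using $n$ new observations.

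Among $M$ candidates, the minimum distance estimator has total variation error at most three times the best error plus $C\sqrt{\log M/n}$, with probability at least $0.99$ [Devroye and Lugosi (2001), Chapter 6]. Pinsker's inequality completes the proof. ∎

## Appendix B: Proofs for Section 4

We work on $\mathcal E$ throughout. The proof of Proposition 4.1 has three steps.

*Step 1:* show that some choice in the search succeeds (Lemma B.2).

*Step 2:* turn the bounds on dictionary pairs into bounds on whole blocks (Lemma B.3).

*Step 3:* apply these bounds to small pieces of the true tree.

Let $\langle\cdot,\cdot\rangle^a$ be the population inner product after regression on $y_a$, with norm $\|\cdot\|_a$. For $J\subset V'$, write $H_J^a$ for the linear combinations of the variables in $J$, equipped with this inner product. Taking residuals identifies $H_J^a$ isometrically with $H_{J\cup\{a\}}\cap y_a^\perp$.

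We have $\|u\|_a^2=\min_t\|u-ty_a\|^2$, and similarly in the sample. The two quadratic forms therefore agree within a factor $1\pm\tau$ on any four coordinates. Hence

$$
|\langle u,w\rangle_n^a-\langle u,w\rangle^a|\le\tau\|u\|_a\|w\|_a \tag{B.1}
$$

whenever $u$ and $w$ involve at most four variables together. For $u,w\in\mathcal D$, the right side is at most $2\tau$.

Regression on $y_a$ does not increase the cross-covariance rank at any edge. It only subtracts multiples of one row, or one column, from the others.

The first lemma is due to Goreinov and Tyrtyshnikov (2011). We include its short proof.

**Lemma B.1.** *Suppose that a matrix $M$ is entrywise within $\delta$ of a matrix of rank at most $r$. Then it has an invertible submatrix $M_{IJ}$ of order at most $r$, possibly zero, such that every entry of $M-M_{\cdot J}M_{IJ}^{-1}M_{I\cdot}$ is at most $(r+1)^2\delta$ in absolute value.*

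*Proof.* If $\operatorname{rank}M\le r$, the residual can be made zero. Otherwise choose an $r\times r$ submatrix $M_{IJ}$ with largest absolute determinant.

Let $x\ne0$ be a residual entry, and border $M_{IJ}$ by the corresponding row and column to obtain $M_+$. Then $|\det M_+|=|x||\det M_{IJ}|$. By Cramer's rule, all entries of $M_+^{-1}$ are at most $1/|x|$ in absolute value. So the least singular value of $M_+$ is at least $|x|/(r+1)$.

It is also at most $(r+1)\delta$, since $M_+$ is entrywise within $\delta$ of a singular matrix. ∎

**Lemma B.2.** *The search in Section 2.2 succeeds for every $V$.*

*Proof.* Take an edge as in Lemma A.3(i), with sides $V_1$ and $V_2$. We first find a pivot for which no tight pair meets both sides. Under Assumption 4.1(ii), any pivot will do.

Under (i), standardize the variables. Let $Z$ be the variable at one endpoint of the edge, and put $c_i=E(y_iZ)$. Choose $a\in V$ to maximize $|c_a|$, and name the sides so that $a\in V_1$. For $i\in V_1\setminus\{a\}$ and $j\in V_2$,

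$$
\operatorname{cov}(y_i,y_j\mid y_a)=c_j\operatorname{cov}(y_i,Z\mid y_a).
$$

By the Cauchy–Schwarz inequality and $c_j^2\le c_a^2$,

$$
\operatorname{corr}^2(y_i,y_j\mid y_a)\le\frac{c_j^2(1-c_a^2)}{1-c_j^2c_a^2}\le\frac{c_a^2}{1+c_a^2}\le\frac12 .
$$

The denominator $1-c_j^2c_a^2$ is positive because $\Sigma$ is nonsingular. By (B.1), the sample partial correlation is at most $2^{-1/2}+3\tau<3/4$ in absolute value. So the pair is not tight.

Every dictionary element is now supported in one side. Consider the matrix $(\langle u,w\rangle_n^a)$, where $u$ runs over the elements supported in $V_1$ and $w$ over those supported in $V_2$. By (B.1), it is entrywise within $2\tau$ of a matrix of rank at most $r$.

Lemma B.1 gives a choice in step 3 for which none of these pairs satisfies (2.1). There is then no arc from $V_1$ to $V_2$. Each strongly connected component lies in one side, and so has at most $2m/3$ elements. ∎

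Now fix *any* successful choice, with output $(A,B)$. Put $B'=B\setminus\{a\}$ and

$$
\beta(u,w)=\langle u,w\rangle^a-\ell(u,w).
$$

Let $\|\beta\|^2_{I,J}$ be the sum of the squared values of $\beta$ over orthonormal bases of $H^a_I$ and $H^a_J$.

The next proof uses two known facts, which we rederive. Latent tree precision matrices are M-matrices up to signs [see Lauritzen, Uhler and Zwiernik (2019)], and such matrices have factor width at most two [Boman et al. (2005)].

**Lemma B.3.** *For all $I\subset A$ and $J\subset B'$, we have $\|\beta\|_{I,J}^2\le C\tau^2|I||J|$.*

*Proof.* No arc leaves $A$. By (2.1) and (B.1),

$$
|\beta(u,w)|\le C\tau\quad\text{for }u,w\in\mathcal D\text{ supported in }A\text{ and }B',\text{ respectively}. \tag{B.2}
$$

Suppose first that Assumption 4.1(ii) holds. For $u=\sum_iu_iy_i$,

$$
\|u\|_a^2=\min_t\|u-ty_a\|^2\ge c_0\sum_iu_i^2\Sigma_{ii}\ge c_0\sum_iu_i^2\|y_i\|_a^2 .
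$$

So the standardized variables have Gram matrix at least $c_0$ times the identity. Together with (B.2), this gives $\|\beta\|_{I,J}^2\le Cc_0^{-2}\tau^2|I||J|$.

Now suppose that (i) holds. Every $u$ supported on two coordinates is a combination of two dictionary elements supported on those coordinates. For a tight pair, take its sample orthonormal basis in $\mathcal D$. For any other pair, take the two variables themselves, whose sample Gram matrix has least eigenvalue at least $1/4$. In both cases the absolute coefficients sum to at most $3\|u\|_a$. Therefore

$$
|\beta(u,w)|\le C\tau\|u\|_a\|w\|_a \tag{B.3}
$$

whenever $u\in H^a_A$ and $w\in H^a_{B'}$ each involve at most two variables.

We next construct a tight frame of such vectors. By changing signs at the nodes, assume that all $\theta_e\ge0$ and all $\sigma_i>0$. If all $\theta_e<1$, the precision matrix of the whole tree has nonpositive off-diagonal entries. Eliminating a node $v$ replaces an entry $\Theta_{ij}$ by $\Theta_{ij}-\Theta_{iv}\Theta_{vj}/\Theta_{vv}$, which preserves this property. By continuity, the precision matrix $\Theta$ of $y_{I\cup\{a\}}$ has nonpositive off-diagonal entries even if some $\theta_e=1$.

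The vector $x=\Theta^{-1}\mathbf 1$ is positive, since all covariances are nonnegative. Comparing entries and using $\Theta x=\mathbf 1$ gives

$$
\Theta=\sum_{i<j}|\Theta_{ij}|\,x_ix_j\Big(\frac{e_i}{x_i}-\frac{e_j}{x_j}\Big)\Big(\frac{e_i}{x_i}-\frac{e_j}{x_j}\Big)'+\sum_i\frac{e_ie_i'}{x_i},
$$

where the $e_i$ are coordinate vectors.

Delete row and column $a$. If $\Gamma$ is the covariance matrix of $y_I$ given $y_a$, we obtain $\Gamma^{-1}=\sum_hb_hb_h'$, where each $b_h$ has at most two nonzero coordinates. Regard the $b_h$ as elements of $H_I^a$. Then

$$
\sum_h(\langle u,b_h\rangle^a)^2=u'\Gamma\Gamma^{-1}\Gamma u=\|u\|_a^2,\qquad \sum_h\|b_h\|_a^2=|I| .
$$

Construct vectors $\tilde b_l$ in $H_J^a$ in the same way. The first identity lets these families replace orthonormal bases in the definition of $\|\beta\|_{I,J}$. By (B.3) and the second identity,

$$
\|\beta\|_{I,J}^2=\sum_{h,l}\beta(b_h,\tilde b_l)^2\le C\tau^2|I||J|.\qquad∎
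$$

**Proof of Proposition 4.1.** Lemma B.2 gives success. Apply Lemma A.3(ii) to the true tree on $V$. Let $J_1,\dots,J_q$ be the leaf sets of the pieces, with $a$ removed. Let $d_h$ be the number of deleted edges adjacent to piece $h$. Then

$$
q\le m/s+1,\qquad |J_h|\le3s,\qquad \sum_hd_h\le2m/s .
$$

Every leaf outside piece $h$ lies beyond one of its $d_h$ deleted edges. So the conditional cross-covariance between $J_h$ and $V'\setminus J_h$ has rank at most $rd_h$.

With orthogonality taken in $\langle\cdot,\cdot\rangle^a$, define

$$
\begin{aligned}
U_h&=\{u\in H^a_{A\cap J_h}:\ u\perp H^a_{V'\setminus J_h},\ \ \ell(u,\cdot)=0\},\\
W_h&=\{w\in H^a_{B'\cap J_h}:\ w\perp H^a_{V'\setminus J_h}\}.
\end{aligned}
$$

Their codimensions are at most $rd_h+r$ and $rd_h$, respectively. Spaces from different pieces are orthogonal, and on $U_h\times W_h$ the inner product equals $\beta$. For $U=\bigoplus_hU_h$ and $W=\bigoplus_hW_h$, Lemma B.3 gives

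$$
\sum_j\rho_j^2(U,W)\le\sum_h\|\beta\|^2_{A\cap J_h,\,B'\cap J_h}\le C\tau^2\sum_h|J_h|^2\le C\tau^2ms .
$$

Under the identification by residuals, $U\subset H_{A\cup\{a\}}$ and $W\subset H_B$. The two codimensions sum to an integer

$$
k\le2r\sum_hd_h+rq+2\le8rm/s .
$$

By (A.1),

$$
\rho_{j+k}(H_A,H_B)\le\rho_{j+k}(H_{A\cup\{a\}},H_B)\le\rho_j(U,W).
$$

This proves (4.1). ∎

**Proof of Theorem 4.1.** Theorem 3.1 and Proposition 4.1 both hold on $\mathcal E$. For a set of size $m$, take $s=\lceil\sqrt{m/\log p}\,\rceil$ in (4.1). Then

$$
R(A,B)\le\frac{8rm}{s}\eta_m^2+C\tau^2ms\le\frac Cn\Big\{m^{3/2}\sqrt{\log p}\,\log\frac{ep}m+m\log p\Big\}.
$$

By (A.3), the sum over all splits is at most

$$
\frac Cn\Big\{p^{3/2}\sqrt{\log p}\sum_{j\ge0}(j+2)(5/6)^{j/2}+p\log^2p\Big\}\le C\frac{p^{3/2}\sqrt{\log p}}n .
$$

Theorem 3.1 gives the loss bound.

Computing $YY'$ takes $O(np^2)$ operations, and all later steps use only this matrix. At a set of size $m$, there are $O(m^{4r+1})$ choices, each checked in $O(m^4)$ operations. Summing with (A.3) gives the stated cost. ∎

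## Appendix C: Proofs for Section 5

We convert a planted instance into a sample from Example 3.1, extract a covariance estimate from the learner, and use it to locate the planted set. Throughout,

$$
s=\lfloor N^\gamma\rfloor,\qquad q=\lfloor N/s\rfloor,\qquad p=N+(q-1)s\in[N,2N],\qquad \mu=\frac1{8\sqrt{\log n}} .
$$

Limits are as $N\to\infty$. For disjoint $s$-sets $S_1,\dots,S_q$, let $D$ be the $p\times p$ matrix with $D_{ij}=1$ if $i\ne j$ lie in the same set, and $D_{ij}=0$ otherwise.

**Lemma C.1.** *For large $n$ and $0\le\mu'\le\mu$, an efficient randomized map sends a fair bit to $N(0,1)$, and sends the bit $1$ to a law within $n^{-4}$ of $N(\mu',1)$ in total variation.*

*Proof.* Let $\phi$ be the standard normal density. Let $g_1$ be the density of $N(\mu',1)$ conditioned to be at most $4\sqrt{\log n}$. The discarded event has probability at most $n^{-4}$, and $g_1/\phi\le e^{1/2}/(1-n^{-4})\le2$. Thus $g_0=2\phi-g_1$ is a density. Send the bit $x$ to a draw from $g_x$. ∎

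**Lemma C.2.** *Let $(S_1,\dots,S_q)$ be uniformly random disjoint $s$-sets. Suppose that the conditional law of a matrix $\hat M$ depends only on their unordered collection. Suppose also that, for some $b>0$ and $\zeta\to0$,*

$$
\|\hat M-bD\|_F^2\le\zeta qs^2b^2 \tag{C.1}
$$

*with probability at least $9/10-o(1)$. Put $\hat S_i=\{j:\hat M_{ij}>b/2\}$. Then, with probability at least $9/10-o(1)$, some $i$ satisfies $|\hat S_i\,\triangle\,S_1|\le4\sqrt\zeta\,s+1$.*

*Proof.* Given $\hat M$ and the unordered collection, $S_1$ is uniform among the $q$ sets. On the event (C.1), Markov's inequality shows that its rows have total squared error at most $\sqrt\zeta s^2b^2$, except with probability $\sqrt\zeta$.

Some row $i\in S_1$ then has squared error at most $\sqrt\zeta sb^2$. Each misclassified $j\ne i$ contributes at least $b^2/4$. ∎

**Lemma C.3.** *Let $\nu$ be $N(0,I_p)$ or the uniform law on $\{-1,1\}^p$, and let $\varepsilon\le e^{-2}$. Suppose that $\chi^2(P\|\nu)\le\varepsilon$, that $Q$ has a density with respect to $\nu$, and that $\mathrm{TV}(P,Q)\le\varepsilon$. For $i\ne j$, put*

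$$
\tilde M_{ij}=E_\nu\big[\min(dQ/d\nu,2)\,x_ix_j\big].
$$

*Then $\sum_{i\ne j}(\tilde M_{ij}-E_Px_ix_j)^2\le C\varepsilon^2\log^2(1/\varepsilon)$.*

*Proof.* Let $h=\min(dQ/d\nu,2)-dP/d\nu$, and take norms under $\nu$. Since $(t-2)_+\le(t-1)^2$,

$$
\|h\|_1\le2\,\mathrm{TV}(P,Q)+\chi^2(P\|\nu)\le3\varepsilon,\qquad \|h\|_2\le4 .
$$

Let $T=\sum_{i<j}t_{ij}x_ix_j$ with $\sum t_{ij}^2=1$, so that $\|T\|_2=1$. Under either law, hypercontractivity gives $\|T\|_k\le k-1$ for $k\ge2$ [O'Donnell (2014), Chapters 9 and 11]. By Hölder's inequality,

$$
|E_\nu hT|\le k\|h\|_1^{1-2/k}\|h\|_2^{2/k}.
$$

Take $k=\log(1/\varepsilon)$ and maximize over $(t_{ij})$. ∎

**Proof of Theorem 5.1(i).** Suppose that such a learner exists. By decreasing $c$, we may take its sample complexity to be at most $p^{3/2-c}/\varepsilon^2$ for large $p$. Set

$$
\gamma=\frac{1-c}2,\qquad n=N^4,\qquad \varepsilon^2=\frac{p^{3/2-c}}n,\qquad \lambda^2=\frac{\mu}{\sqrt n}.
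$$

*Step 1: a Gaussian sample.* Let $\mathsf G$ denote a symmetric $p\times p$ matrix with independent $N(0,1)$ entries above the diagonal and $N(0,2)$ entries on it.

Apply Lemma C.1 with shift $\mu$ to the edge indicators of the input graph. Add $q-1$ new groups of $s$ indices. Fill in the diagonal and all new entries as in $\mathsf G$, adding $\mu$ to the off-diagonal entries within each new group. Finally, permute the $p$ indices uniformly, and call the result $\Gamma$.

Under the planted law, let $S_1$ be the image of the clique and $S_2,\dots,S_q$ the images of the new groups. These are uniformly random disjoint sets. Given them, $\Gamma$ is within $o(1)$ of $\mu D+\mathsf G$ in total variation.

Put $\Sigma=I+\lambda^2D$. This is a model (1.1): join $q$ stars and the remaining variables by edges with $\theta_e=0$. We claim that $W=nI+\sqrt n\,\Gamma$ is within $o(1)$ of the Wishart law with scale $\Sigma$ and $n$ degrees of freedom.

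When $n/p^3\to\infty$, the Wishart law with identity scale is within $o(1)$ of $nI+\sqrt n\,\mathsf G$ in total variation [Jiang and Li (2015), Bubeck et al. (2016)]. So it suffices to compare $\Sigma^{1/2}\mathsf G\Sigma^{1/2}$ with $\mathsf G$. The law of $\mathsf G$ is isotropic on the space of symmetric matrices. The map $X\mapsto\Sigma^{1/2}X\Sigma^{1/2}$ is self-adjoint on that space, with eigenvalues $1+O(s\lambda^2)$. The Kullback–Leibler divergence is therefore $O(p^2s^2/n)=o(1)$, which proves the claim.

If $W$ is not positive definite, declare that there is no clique. Otherwise put $Y=W^{1/2}O$, where $O$ is a uniformly random $p\times n$ matrix with orthonormal rows. By rotational invariance, $Y$ is within $o(1)$ of a sample of size $n$ from $N(0,\Sigma)$.

*Step 2: an Ising sample.* Within a group, $y_i=\lambda g+\sqrt{1-\lambda^2}\,\xi_i$ with $g\sim N(0,1)$. Replace $g$ by a uniform sign. This affects only the normalized group sum, which has the law of $\sqrt\vartheta g+\xi$, where $\vartheta=s\lambda^2/(1-\lambda^2)$.

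The two laws of $g$ share their first three moments. The density ratio of the sign mixture to $N(0,1)$ is at least $e^{-\vartheta/2}$. Expanding in Hermite polynomials bounds the $\chi^2$ divergence by

$$
e^{\vartheta/2}\sum_{k\ge4,\ k\text{ even}}\frac{\{(k-1)!!-1\}^2}{k!}\,\vartheta^k\le C\vartheta^4 .
$$

Since $nq\vartheta^4=O(qs^4/n)=o(1)$, replacing all $nq$ factors changes the sample by $o(1)$ in total variation.

After the replacement, the signs of the coordinates follow a latent tree Ising model exactly. Its off-diagonal covariances are $bD$, where

$$
b=\{2\Phi(\lambda/\sqrt{1-\lambda^2})-1\}^2\asymp\lambda^2
$$

and $\Phi$ is the standard normal distribution function. Thus we give an Ising learner the signs of $Y$. We give a Gaussian learner $Y$ itself, and in that case put $b=\lambda^2$.

*Step 3: extracting covariances.* At a cost of $o(1)$ in probability, suppose that the sample is exactly from the target law $P$. In the Gaussian and Ising cases, respectively,

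$$
1+\chi^2(P\|\nu)=\det(I-b^2D^2)^{-1/2},\qquad 1+\chi^2(P\|\nu)=\Big\{\frac{(1+b)^s+(1-b)^s}2\Big\}^q .
$$

In both cases, $\chi^2(P\|\nu)=O(qs^2b^2)=O(N^{-5/2})$, whereas $\varepsilon\ge N^{-3/2}$. So Lemma C.3 applies to the learner's output with probability at least $9/10$.

The integrands defining $\tilde M$ have second moments at most $4$. Monte Carlo sampling from $\nu$ therefore estimates $\tilde M$ within $\varepsilon$ in Frobenius norm, in polynomial time and with probability $1-o(1)$. The resulting $\hat M$, with zero diagonal, satisfies (C.1) with

$$
\zeta=O\Big(\frac{\varepsilon^2\log^2N}{qs^2b^2}\Big)=O(N^{-c/2}\log^3N).
$$

*Step 4: the test.* Declare a clique if, for some $i$, the original vertices in $\hat S_i$ number at least $s/2$ and span a subgraph of edge density at least $3/4$. By Lemma C.2, this happens with probability at least $9/10-o(1)$ under the planted law.

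Under $G(N,1/2)$, Hoeffding's inequality bounds the probability that any such vertex set exists by

$$
\sum_{t\ge s/2}N^te^{-t(t-1)/16}=o(1).
$$

This contradicts Assumption 5.1. ∎

**Proof of Theorem 5.1(ii).** Let $\alpha=(3-c)/2$, $n=\lceil N^\alpha\rceil$ and $\kappa=\lfloor n^\gamma\rfloor$. Choose $\gamma<1/2$ so close to $1/2$ that

$$
1+\gamma-2\alpha(1-\gamma)>0. \tag{C.2}
$$

This is possible because the left side tends to $c/2$. Also $n\ge\lceil p^{3/2-c}\rceil$ for large $N$.

Draw $T^2\sim\chi_n^2$ and put $\mu'=\mu T/(2\sqrt n)$. With probability $1-o(1)$ we have $\mu'\le\mu$. Otherwise, declare that nothing is planted. Apply Lemma C.1 with shift $\mu'$ to the input matrix, and multiply on the right by a uniform orthogonal matrix.

Under the planted law with row set $S$, the result is within $o(1)$ of

$$
\mu'\sqrt\kappa\,\mathbf 1_Su'+E=\lambda\mathbf 1_Sg'+E,\qquad \lambda=\frac\mu2\sqrt{\kappa/n}.
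$$

Here $u$ is uniform on the unit sphere, $g=Tu\sim N(0,I_n)$, and $E$ is an independent standard Gaussian matrix.

Append $q-1$ independent groups of $s$ rows with the same one-factor law, and permute all rows uniformly. Up to $o(1)$ in total variation, this is a sample from the latent tree covariance

$$
\Sigma=I+\lambda^2\sum_{h=1}^q\mathbf 1_{S_h}\mathbf 1_{S_h}',\qquad\|\Sigma\|_{\rm op}\le2 .
$$

Suppose that $N(0,\hat\Sigma)$ is within $1/2$ of $N(0,\Sigma)$ in total variation. Their Hellinger affinity is then at least $1/2$. It equals $\prod_i\{2\sqrt{x_i}/(1+x_i)\}^{1/2}$, where the $x_i$ are the eigenvalues of $\Sigma^{-1}\hat\Sigma$. Hence all $x_i$ lie in a fixed compact subset of $(0,\infty)$, and $\sum_i(x_i-1)^2\le C$. It follows that $\|\hat\Sigma-\Sigma\|_F^2\le C$.

On the other hand, (C.2) gives

$$
qs^2\lambda^4\asymp\mu^4N^{1+\gamma-2\alpha(1-\gamma)}\to\infty .
$$

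So the off-diagonal part of $\hat\Sigma$ satisfies (C.1) with $b=\lambda^2$.

Declare a planted submatrix if some $\hat S_i$ contains at least $s/2$ original rows, and at least $\kappa$ columns of the input each have ones in at least $3/4$ of those rows. By Lemma C.2, the test has power at least $9/10-o(1)$. Its size is at most

$$
\sum_{t\ge s/2}N^tn^\kappa e^{-t\kappa/8}=o(1).
$$

This contradicts Assumption 5.2. ∎

## References

Aho, A. V., Sagiv, Y., Szymanski, T. G. and Ullman, J. D. (1981). Inferring a tree from lowest common ancestors with an application to the optimization of relational expressions. *SIAM J. Comput.* **10**.

Aizenbud, Y., Jaffe, A., Wang, M., Hu, A., Amsel, N., Nadler, B., Chang, J. T. and Kluger, Y. (2023). Spectral top-down recovery of latent tree models. *Inf. Inference* **12**.

Anandkumar, A., Chaudhuri, K., Hsu, D., Kakade, S. M., Song, L. and Zhang, T. (2011). Spectral methods for learning multivariate latent tree structure. *NeurIPS*.

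Anderson, T. W. (1951). Estimating linear restrictions on regression coefficients for multivariate normal distributions. *Ann. Math. Statist.* **22**.

Berthet, Q. and Rigollet, P. (2013). Complexity theoretic lower bounds for sparse principal component detection. *COLT*.

Bhattacharyya, A., Gayen, S., Price, E. and Vinodchandran, N. V. (2021). Near-optimal learning of tree-structured distributions by Chow–Liu. *STOC*.

Boman, E. G., Chen, D., Parekh, O. and Toledo, S. (2005). On factor width and symmetric H-matrices. *Linear Algebra Appl.* **405**.

Brennan, M. and Bresler, G. (2019). Optimal average-case reductions to sparse PCA: From weak assumptions to strong hardness. *COLT*.

Brennan, M. and Bresler, G. (2020). Reducibility and statistical-computational gaps from secret leakage. *COLT*.

Bubeck, S., Ding, J., Eldan, R. and Rácz, M. Z. (2016). Testing for high-dimensional geometry in random graphs. *Random Structures Algorithms* **49**.

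Bunea, F., She, Y. and Wegkamp, M. H. (2011). Optimal selection of reduced rank estimators of high-dimensional matrices. *Ann. Statist.* **39**.

Choi, M. J., Tan, V. Y. F., Anandkumar, A. and Willsky, A. S. (2011). Learning latent tree graphical models. *J. Mach. Learn. Res.* **12**.

Cryan, M., Goldberg, L. A. and Goldberg, P. W. (2001). Evolutionary trees can be learned in polynomial time in the two-state general Markov model. *SIAM J. Comput.* **31**.

Daskalakis, C. and Pan, Q. (2021). Sample-optimal and efficient learning of tree Ising models. *STOC*.

Davidson, K. R. and Szarek, S. J. (2001). Local operator theory, random matrices and Banach spaces. In *Handbook of the Geometry of Banach Spaces* **1**. North-Holland.

Devroye, L. and Lugosi, G. (2001). *Combinatorial Methods in Density Estimation*. Springer.

Erdős, P. L., Steel, M. A., Székely, L. A. and Warnow, T. J. (1999). A few logs suffice to build (almost) all trees (I). *Random Structures Algorithms* **14**.

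Fan, J., Liao, Y. and Wang, W. (2016). Projected principal component analysis in factor models. *Ann. Statist.* **44** 219–254.

Felsenstein, J. (1973). Maximum-likelihood estimation of evolutionary trees from continuous characters. *Amer. J. Hum. Genet.* **25**.

Goreinov, S. A. and Tyrtyshnikov, E. E. (2011). Quasioptimality of skeleton approximation of a matrix in the Chebyshev norm. *Dokl. Math.* **83**.

Hackbusch, W. (1999). A sparse matrix arithmetic based on $\mathcal H$-matrices. Part I. *Computing* **62**.

Jiang, T. and Li, D. (2015). Approximation of rectangular beta-Laguerre ensembles and large deviations. *J. Theoret. Probab.* **28**.

Kandiros, V., Daskalakis, C., Dagan, Y. and Choo, D. (2023). Learning and testing latent-tree Ising models efficiently. *COLT*.

Lauritzen, S., Uhler, C. and Zwiernik, P. (2019). Maximum likelihood estimation in Gaussian models under total positivity. *Ann. Statist.* **47**.

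Ma, Z. and Wu, Y. (2015). Computational barriers in minimax submatrix detection. *Ann. Statist.* **43**.

O'Donnell, R. (2014). *Analysis of Boolean Functions*. Cambridge Univ. Press.

Soloff, J. A., Guntuboyina, A. and Jordan, M. I. (2020). Covariance estimation with nonnegative partial correlations. arXiv preprint.

Wang, Y., Gao, M., Tai, W. M., Aragam, B. and Bhattacharyya, A. (2024). Optimal estimation of Gaussian (poly)trees. *AISTATS*.
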